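\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbG}{{\mathbb G}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\Qbar}{{\overline{\mathbb Q}}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\bR}{{\mathbf R}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\Ddim}{\operatorname{Ddim}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\op}{\operatorname{op}}
\newcommand{\id}{\operatorname{id}}
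\newcommand{\str}{\operatorname{str}}

\title[Diagonal dimension, Fermat varieties and Belyi's theorem]
{Diagonal dimension, Fermat varieties and Belyi's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The diagonal dimension of a smooth projective variety of dimension $n$
lies between $n$ and $2n$. For a curve with a nonzero holomorphic form
it takes the maximal value. We show that this fails in every dimension
$n\geq 2$: the smallest diagonal dimension of a complex variety with a
nonzero holomorphic $n$-form is $n+1$. It is attained by Calabi--Yau
varieties and by varieties with ample canonical bundle. We also prove
that for a complex curve $C$ of positive genus the diagonal dimension
of $C\times C$ is $3$ if $C$ can be defined over a number field, and is
$4$ otherwise. Every abelian surface defined over a number field has
diagonal dimension $3$.
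\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Diagonal dimension}
Let $X$ be a smooth complex projective variety of dimension $n$. The
structure sheaf $\cO_\Delta$ of the diagonal in $X\times X$ can be built
from one external tensor product $E\boxtimes F$ of perfect complexes by
taking shifts, finite sums, summands and cones. The least possible
number of cones is called the {\it diagonal dimension} of $X$ and is
denoted by $\Ddim X$. This invariant of the derived category was
introduced by Ballard and Favero \cite{BF} and studied for DG algebras
by Elagin and Lunts \cite{EL}. It bounds the Rouquier dimension from
above, and
\begin{equation}\label{range}
n\leq \Ddim X\leq 2n
\end{equation}
(see \cite{Ro}, \cite{BF}). Beilinson's resolution shows that
$\Ddim \bbP^n=n$. The case of curves was settled by Olander \cite{Ol}.

\begin{theo}\label{curves}
A smooth projective curve of positive genus has diagonal dimension $2$.
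\end{theo}

So for curves the upper bound in (\ref{range}) is reached exactly when
there is a nonzero holomorphic form. This leads to the following
question (compare \cite{Ol}).

\medskip

\noindent{\bf Question.} Assume that $H^0(X,\omega_X)\neq 0$. Is
$\Ddim X=2\dim X$?

\medskip

\subsection{Fermat varieties and varieties over number fields}
We show that the answer is negative in every dimension $n\geq 2$, and we
find the optimal lower bound. For an even number $N$ let $X_{n,N}$ be
the double cover of $\bbP^n$ branched along the Fermat hypersurface of
degree $N$. Its canonical bundle is trivial for $N=2n+2$ and ample for
$N>2n+2$.

\begin{theo}\label{main-fermat}
Let $n\geq 1$.

a) If $X$ has dimension $n$ and $H^0(X,\omega_X)\neq 0$, then
$\Ddim X\geq n+1$.

b) For every even $N\geq 2n+2$ we have
$H^0(X_{n,N},\omega)\neq 0$ and $\Ddim X_{n,N}=n+1$.
\end{theo}

For powers of a curve the answer to the Question depends on the field
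of definition.

\begin{theo}\label{main-belyi}
Let $C$ be a smooth complex projective curve of positive genus. Then
$$\Ddim (C\times C)=\begin{cases}
3, & \text{if $C$ can be defined over $\Qbar$,}\\
4, & \text{otherwise.}
\end{cases}$$
For any $n\geq 2$ we have $\Ddim C^n<2n$ if and only if $C$ can be
defined over $\Qbar$.
\end{theo}

\begin{example}
Let $E_\lambda$ be the Legendre elliptic curve. Then
$\Ddim(E_\lambda\times E_\lambda)$ is $3$ for algebraic $\lambda$ and
$4$ for transcendental $\lambda$. Hence the diagonal dimension is not
additive for products of varieties, and it is neither upper nor lower
semicontinuous in smooth projective families.
\end{example}

Every abelian variety of dimension at least $2$ over a number field
also gives a negative answer to the Question.

\begin{theo}\label{main-abelian}
Let $X$ be an abelian variety of dimension $n\geq 1$ which can be
defined over $\Qbar$. Then
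$$n+1\leq \Ddim X\leq \lceil 3n/2\rceil .$$
If $n=2$, then $X$ and its Kummer K3 surface have diagonal dimension
$3$.
\end{theo}

We obtain the upper bounds by comparing sheaves on $X$ with commutative
diagrams of vector spaces indexed by a product of chains. The closest
earlier work is that of Ballard, Favero and Katzarkov \cite{BFK}. They
bound the Rouquier dimension of weighted Fermat hypersurfaces, and of
some of their products, by passing to tensor products of Dynkin quivers.
Our upper bound for $X_{n,N}$ is an adaptation of their argument to the
diagonal. Diagonal dimensions of such tensor products are also discussed
in \cite{EL}. Belyi's theorem lets us apply the same comparison to all
curves over $\Qbar$.

The lower bounds come from two separate arguments. The first shows that
a holomorphic $p$-form has no short representative in the Hochschild
complex of a generator. The second uses the Kodaira--Spencer class of a
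derivation of $\bbC$. Both rely on the ghost lemma \cite{Ch}, \cite{Ro}.

\subsection{Organization of the paper}
Part 1 contains the upper bounds. In Section \ref{basic} we recall the
definition and its formal properties, in Section \ref{diagrams} we treat
diagrams and Fermat stacks, and in Section \ref{upper} we apply this to
varieties. In Part 2 we prove the lower bounds (Theorems \ref{forms} and
\ref{KS}). The three theorems above are deduced in Section \ref{final},
where we also indicate what remains open. Two facts on ghost morphisms
are recalled in the appendix.

\part{Upper bounds}

\section{Diagonal dimension and morphisms}\label{basic}

The base field is $\bbC$. A ``variety'' is smooth, connected and
projective. A ``stack'' is a smooth proper Deligne--Mumford stack with
projective coarse moduli space. We write $D(X)$ for the bounded derived
category of coherent sheaves, and all functors between such categories
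are derived. We put $\cO_\Delta=\Delta_*\cO_X$, where
$\Delta:X\to X\times X$ is the diagonal morphism. For a DG algebra $A$
we put $A^e=A^{\op}\otimes A$.

Let $P$ be an object of a triangulated category. Denote by
$\langle P\rangle_1$ the class of summands of finite sums of shifts of
$P$. Denote by $\langle P\rangle_{d+1}$ the class of summands of
extensions of an object of $\langle P\rangle_1$ by an object of
$\langle P\rangle_d$. An exact functor $\Phi$ takes
$\langle P\rangle_d$ into $\langle \Phi(P)\rangle_d$.

\begin{defi}
The {\rm diagonal dimension} $\Ddim X$ of a stack $X$ is the least $d$
such that $\cO_\Delta\in\langle E\boxtimes F\rangle_{d+1}$ for some
$E,F\in D(X)$.
\end{defi}

\begin{remark}\label{dictionary}
We will use the following standard description of $D(X\times X)$ (see
\cite{To}, and \cite{BFN} for stacks). Let $G$ be a classical generator
of $D(X)$ and $A=\bR\Hom(G,G)$. Then $\bR\Hom(G\boxtimes G^\vee,-)$ is
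an equivalence $D(X\times X)\simeq\Perf(A^e)$. It sends
$G\boxtimes G^\vee$ to $A^e$ and $\cO_\Delta$ to $A$. External products
correspond to bimodules $M\otimes_\bbC M'$, where $M$ is a perfect left
module and $M'$ is a perfect right module.
\end{remark}

\begin{prop}\label{functorial}
a) If $f:Y\to X$ is a surjective morphism of varieties of the same
dimension, then $\Ddim X\leq \Ddim Y$.

b) If a finite group $\Gamma$ acts on a variety $Y$, then
$\Ddim Y=\Ddim [Y/\Gamma]$.

c) Stacks related by a Fourier--Mukai equivalence have the same diagonal
dimension.
\end{prop}

\begin{proof}
a) The Jacobian of $f$ and the trace map give morphisms
$$\cO_X\to f_*\cO_Y\to f_*\omega_{Y/X}\to\cO_X$$
whose composition is multiplication by $\deg f$. So $\cO_X$ is a summand
of $f_*\cO_Y$. Hence $\cO_{\Delta_X}$ is a summand of
$(f\times f)_*\cO_{\Delta_Y}=\Delta_*f_*\cO_Y$. It remains to note that
$(f\times f)_*(E\boxtimes F)=f_*E\boxtimes f_*F$.

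b) Let $f:Y\to X=[Y/\Gamma]$ be the projection. Again $\cO_X$ is a
summand of $f_*\cO_Y$, so $\Ddim X\leq\Ddim Y$. The functor
$(f\times f)^*$ also preserves external products. It sends
$\cO_{\Delta_X}$ to the sum of the structure sheaves of the graphs of
all $\gamma\in\Gamma$, and one of these is $\cO_{\Delta_Y}$. This gives
the opposite inequality.

c) Convolution with the kernel on one side and with the inverse kernel
on the other side preserves the diagonal and takes external products to
external products.
\end{proof}

\section{Diagrams of vector spaces and Fermat stacks}\label{diagrams}

\subsection{Tensor products of path algebras}
By a path algebra we mean the path algebra of a finite quiver without
oriented cycles. Let $A_m$ be the path algebra of the quiver
$1\to 2\to\dots\to m$, so that $A_1=\bbC$. A module over
$A_{m_1}\otimes\dots\otimes A_{m_r}$ is a commutative diagram of vector
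spaces indexed by a product of $r$ chains.

\begin{prop}\label{embedding}
Let $\cX$ be a stack with a tilting bundle $\cT$. Let $B$ be a finite
dimensional algebra which is derived equivalent to a tensor product of
$r$ path algebras. Assume that there is an object $T\in\Perf(B)$ such
that
$$\End(T)\simeq\End(\cT),\qquad \Hom(T,T[i])=0\ \text{ for $i\neq 0$}.$$
Then $\Ddim\cX\leq r$.
\end{prop}

\begin{proof}
We may assume that $B$ itself is a tensor product of $r$ path algebras.
A path algebra has a resolution of length one by finitely generated
projective bimodules. The tensor product of these resolutions shows that
$B\in\langle B^e\rangle_{r+1}$.

Represent $T$ by a bounded complex of finitely generated projective
right $B$-modules. Let $A$ be its DG algebra of endomorphisms and let
$T^\vee=\Hom_B(T,B)$. The functor
$$D(B^e)\to D(A^e),\qquad M\mapsto T\otimes_BM\otimes_BT^\vee$$
sends $B$ to $A$ and $B^e$ to $T\otimes_\bbC T^\vee$. Therefore
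$A\in\langle T\otimes_\bbC T^\vee\rangle_{r+1}$.

The cohomology of $A$ is concentrated in degree zero, so $A$ is
quasi-isomorphic to the algebra $\End(\cT)$. By Remark \ref{dictionary}
this algebra is a perfect bimodule over itself, so it has finite global
dimension. The DG $A$-modules $T$ and $T^\vee$ have finite dimensional
cohomology and hence are perfect. Now apply Remark \ref{dictionary} with
$G=\cT$.
\end{proof}

The next lemma is classical. It allows us to count two factors $A_2$ as
one.

\begin{lemma}\label{square}
The algebra $A_2\otimes A_2$ is derived equivalent to a path algebra of
type $D_4$.
\end{lemma}

\begin{proof}
The indecomposable projective modules form a commutative square of
inclusions $P_{00}\subset P_{10},P_{01}\subset P_{11}$. Let $M$ be the
cokernel of $P_{00}\to P_{10}\oplus P_{01}$. This projective resolution
of $M$ gives
$$\bR\Hom(M,P_{10})=\bR\Hom(M,P_{01})=0,\qquad
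\bR\Hom(M,M)=\bR\Hom(M,P_{11})=\bbC.$$
Hence $P_{10}\oplus P_{01}\oplus M\oplus P_{11}$ is a tilting module.
Its endomorphism algebra is the path algebra of the quiver with three
arrows $P_{10}\to M$, $P_{01}\to M$, $M\to P_{11}$.
\end{proof}

\subsection{Fermat stacks}
Let $n\geq 1$ and let $\bp=(p_0,\dots,p_{n+1})$ be a sequence of integers
$p_i\geq 2$. Put
$$U(\bp)=\Big\{x\in\bbC^{n+2}\setminus\{0\}\ \Big\vert\
\sum x_i^{p_i}=0\Big\},$$
$$G(\bp)=\{t\in\bbG_m^{n+2}\ \vert\ t_0^{p_0}=\dots=t_{n+1}^{p_{n+1}}\}.$$

\begin{defi}
The {\rm Fermat stack} $\cX(\bp)$ is the quotient $[U(\bp)/G(\bp)]$.
\end{defi}

The functions $x_i^{p_i}$ identify the coarse moduli space of $\cX(\bp)$
with a hyperplane $\bbP^n\subset\bbP^{n+1}$. The stack $\cX(\bp)$ is
obtained from this $\bbP^n$ by extracting roots of orders $p_i$ along
the $n+2$ coordinate hyperplanes. In \cite{HIMO} it is called a
Geigle--Lenzing projective space. We need the following known result.

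\begin{theo}\label{known}
a) The stack $\cX(\bp)$ has a tilting bundle.

b) If $\sum 1/p_i\leq 1$, then there is a full and faithful exact
$\bbC$-linear functor
$$D(\cX(\bp))\to\Perf(A_{p_0-1}\otimes\dots\otimes A_{p_{n+1}-1}).$$
\end{theo}

\begin{proof}
Both statements are contained in \cite{HIMO}. Part b) is the combination
of two facts. First, the singularity category of the hypersurface
$\sum x_i^{p_i}=0$, graded by the characters of $G(\bp)$, is equivalent
to the category on the right (\cite{FU}, and \cite{KLM} for $n=1$).
Second, Orlov's theorem \cite{Or} embeds $D(\cX(\bp))$ in this
singularity category when the Gorenstein parameter is not positive, that
is when $\sum 1/p_i\leq 1$. For gradings by a group with torsion Orlov's
theorem is proved in \cite{BFK} and \cite{HIMO}.
\end{proof}

\begin{cor}\label{count}
Let $\bp^{(1)},\dots,\bp^{(s)}$ be sequences each of which satisfies
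$\sum 1/p_i\leq 1$. Suppose that, taken together, they have $a$ entries
equal to $3$ and $b$ entries greater than $3$. Then
$$\Ddim\big(\cX(\bp^{(1)})\times\dots\times\cX(\bp^{(s)})\big)
\leq\lceil a/2\rceil+b.$$
\end{cor}

\begin{proof}
Choose a tilting bundle $\cT_j$ on $\cX(\bp^{(j)})$ and let $T_j$ be its
image under the functor in Theorem \ref{known}. Then
$\cT=\boxtimes_j\cT_j$ is a tilting bundle on the product. Let $B$ be
the tensor product of the algebras $A_{p-1}$ over all entries $p$ of all
the sequences. By the K\"unneth formula the object
$T=\bigotimes_jT_j\in\Perf(B)$ has the same graded endomorphism algebra
as $\cT$.

An entry $p=2$ contributes the trivial factor $\bbC$ to $B$. The entries
$p=3$ contribute $A_2^{\otimes a}$. Group these factors in pairs and
apply Lemma \ref{square}. Since a tensor product of tilting objects is a
tilting object, $B$ is derived equivalent to a tensor product of
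$\lceil a/2\rceil+b$ path algebras. So Proposition \ref{embedding}
applies.
\end{proof}

\section{Fermat varieties and products of curves}\label{upper}

\begin{prop}\label{upper-fermat}
If $N\geq 2n+2$ is even, then $\Ddim X_{n,N}\leq n+1$.
\end{prop}

\begin{proof}
Take $\bp=(2,N,\dots,N)$ with $n+1$ entries equal to $N$. Then
$\sum 1/p_i=1/2+(n+1)/N\leq 1$. The elements $(t^{N/2},t,\dots,t)$ form
a subgroup $\bbG_m\subset G(\bp)$ with a finite quotient $\Gamma$. This
subgroup acts freely on $U(\bp)$, because the last $n+1$ coordinates
have no common zero there. The quotient $U(\bp)/\bbG_m$ is $X_{n,N}$.
Thus $\cX(\bp)=[X_{n,N}/\Gamma]$. Now use Proposition \ref{functorial}
b) and Corollary \ref{count} with $a=0$, $b=n+1$.
\end{proof}

The following form of Belyi's theorem is well known. For us it is
essential that two of the three ramification indices can be chosen to be
$2$ and $3$.

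\begin{lemma}\label{belyi}
Let $C$ be a curve of positive genus which can be defined over $\Qbar$.
Then there exist a finite cover $\tilde C\to C$, a finite group $\Gamma$
acting on $\tilde C$, and an integer $m\geq 6$ such that
$[\tilde C/\Gamma]\simeq\cX(2,3,m)$.
\end{lemma}

\begin{proof}
By \cite{Be} there is a finite morphism $\beta:C\to\bbP^1$ which is
unramified outside $\{0,1,\infty\}$. Consider the map
$$j:\bbP^1\to\bbP^1,\qquad
j(\lambda)=\frac{(\lambda^2-\lambda+1)^3}{\lambda^2(\lambda-1)^2}.$$
It is branched only over $0$, $27/4$ and $\infty$. All points over $0$
have ramification index $3$, all points over $27/4$ have index $2$, and
$j^{-1}(\infty)=\{0,1,\infty\}$. Hence $j\beta$ is branched only over
the same three points, and again has all indices equal to $3$ over $0$
and to $2$ over $27/4$.

Let $\tilde C\to\bbP^1$ be the Galois closure of $j\beta$, with group
$\Gamma$. Its ramification index over a point is the least common
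multiple of the indices of $j\beta$ over this point. So these indices
are $3$, $2$ and some $m$. Therefore $[\tilde C/\Gamma]$ is the root
stack of $\bbP^1$ with orders $2,3,m$ at three points, that is
$\cX(2,3,m)$. Finally
$$0\leq 2g(\tilde C)-2=\vert\Gamma\vert\,(1/6-1/m),$$
so $m\geq 6$.
\end{proof}

\begin{theo}\label{upper-curves}
Let $X$ be a variety of dimension $n$. Assume that there is a surjective
morphism $C_1\times\dots\times C_n\to X$, where all the curves $C_i$ can
be defined over $\Qbar$. Then $\Ddim X\leq\lceil 3n/2\rceil$.
\end{theo}

\begin{proof}
After passing to covers we may assume that all $C_i$ have positive
genus. Choose $\tilde C_i,\Gamma_i,m_i$ as in Lemma \ref{belyi}. By
Proposition \ref{functorial} a), b)
$$\Ddim X\leq\Ddim\prod_i\tilde C_i=\Ddim\prod_i\cX(2,3,m_i).$$
By Corollary \ref{count} with $a=b=n$ the last number is at most
$\lceil n/2\rceil+n$.
\end{proof}

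\part{Lower bounds and exact values}

\section{Holomorphic forms and short Hochschild cycles}

The goal of this section is the following estimate.

\begin{theo}\label{forms}
Let $X$ be a variety such that $H^0(X,\Omega^p_X)\neq 0$ for some
$p\geq 1$. Then $\Ddim X\geq p+1$.
\end{theo}

All Hochschild complexes below are taken over $\bbC$. For a DG algebra
$A$ let
$$C(A)=\bigoplus_{s\geq 0}A\otimes A[1]^{\otimes s}$$
be its Hochschild chain complex, and let $F_dC(A)$ be the subcomplex of
chains of length $s\leq d$. Denote by $F_dHH_\bullet(A)$ the image of
its homology in $HH_\bullet(A)$. This filtration is exhaustive and
bounded below. So it gives a convergent spectral sequence, functorial in
$A$,
\begin{equation}\label{ss}
E^2_{s,w}=HH_s(H^\bullet A)^w\ \Longrightarrow\ HH_{s-w}(A).
\end{equation}
Here $H^\bullet A$ is considered as a graded algebra, $s$ is the length
and $w$ is the internal degree.

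\begin{lemma}\label{short}
If $A\in\langle A^e\rangle_{d+1}$, then
$F_dHH_\bullet(A)=HH_\bullet(A)$.
\end{lemma}

\begin{proof}
Let $R=\bigoplus_{s\geq 0}A\otimes A[1]^{\otimes s}\otimes A$ be the bar
resolution of $A$ and let $R_s\subset R$ be the sub-bimodule of words of
length at most $s$, with $R_{-1}=0$. The augmented bar resolution is
contractible as a complex of vector spaces. The contracting homotopy
inserts $1$ on the left, so it maps $R_{s-1}$ to $R_s$. Hence for
$s\geq 0$ it induces a null-homotopy of the projection
$R/R_{s-1}\to R/R_s$. In particular this projection is zero on
cohomology, i.e. it is an $A^e$-ghost.

By Lemma \ref{ghost} the morphism $R\to R/R_d$ is zero in $D(A^e)$. Both
bimodules are h-projective. Tensoring with $A$ over $A^e$ we find that
$C(A)\to C(A)/F_dC(A)$ is zero on homology, as claimed.
\end{proof}

Let $K$ be a field containing $\bbC$ and let $V\neq 0$ be a finite
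dimensional graded $K$-vector space. A homogeneous basis of $V$ defines
the supertrace map $\str:C(\End_KV)\to C(K)$,
\begin{equation}\label{trace}
\str(a_0\otimes\dots\otimes a_s)=\sum\pm\,
(a_0)_{i_0i_1}\otimes(a_1)_{i_1i_2}\otimes\dots\otimes(a_s)_{i_si_0}.
\end{equation}
It preserves the length and the internal degree. By Morita invariance it
is a quasi-isomorphism.

\begin{lemma}\label{triangular}
Let $H$ be a finite dimensional graded $\bbC$-algebra. Any homomorphism
of graded $\bbC$-algebras $H\to\End_KV$ induces the zero map
$HH_s(H)\to HH_s(\End_KV)$ for all lengths $s>0$.
\end{lemma}

\begin{proof}
The Jacobson radical $J\subset H$ is a nilpotent graded ideal, and $H/J$
is a product of algebras of endomorphisms of graded $\bbC$-vector
spaces. Hence every graded $K\otimes H/J$-module is obtained by
extension of scalars from a graded $H/J$-module. In particular
$J^iV/J^{i+1}V\simeq K\otimes W_i$ for some graded $H$-modules $W_i$.

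Choose homogeneous $\bbC$-bases of the $W_i$ and lift them to a
homogeneous $K$-basis of $V$. In this basis the elements of $H$ act by
block triangular matrices whose diagonal blocks have entries in $\bbC$.
For such matrices a term in (\ref{trace}) can be nonzero only if all the
indices $i_0,\dots,i_s$ belong to the same block. So the composition
$C(H)\to C(\End_KV)\to C(K)$ factors through the subcomplex $C(\bbC)$.
But $HH_s(\bbC)=0$ for $s>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{forms}]
Assume that $\cO_\Delta\in\langle E\boxtimes F\rangle_{p+1}$. Choose a
classical generator $G$ of $D(X)$ which has $E$ and $F^\vee$ as
summands, and put $A=\bR\Hom(G,G)$. By Remark \ref{dictionary} we have
$A\in\langle A^e\rangle_{p+1}$. So by Lemma \ref{short}
\begin{equation}\label{all-short}
HH_p(A)=F_pHH_p(A).
\end{equation}

Let $K=\bbC(X)$ and let $G_\eta\neq 0$ be the restriction of $G$ to the
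generic point. Put $A'=\bR\Hom_K(G_\eta,G_\eta)$. Then
$H^\bullet A'=\End_KV$, where $V=H^\bullet(G_\eta)$. Restriction defines
a homomorphism of DG algebras $A\to A'$ and hence a map
$$\rho:HH_p(A)\to HH_p(A').$$
By \cite{Ke} and the Hochschild--Kostant--Rosenberg theorem, $\rho$ is
identified with the restriction map
$$\bigoplus_qH^q(X,\Omega_X^{p+q})\to\Omega^p_{K/\bbC}.$$
This map is injective on $H^0(X,\Omega_X^p)$, so $\rho\neq 0$.

Now compare the spectral sequences (\ref{ss}) for $A$ and $A'$. By
(\ref{trace}) the second one is concentrated in internal degree $w=0$.
Hence $F_{p-1}HH_p(A')=0$. Since $X$ is projective, the algebra
$H^\bullet A$ is finite dimensional. So by Lemma \ref{triangular} the
map on the terms $E^2_{p,0}$ is zero, and then so is the map on
$E^\infty_{p,0}$. This means that
$$\rho(F_pHH_p(A))\subset F_{p-1}HH_p(A')=0.$$
Together with (\ref{all-short}) this gives $\rho=0$, a contradiction.
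\end{proof}

\begin{remark}
For $p=\dim X=1$ we recover Theorem \ref{curves} over $\bbC$.
\end{remark}

\section{Derivations of the base field}

Let $\partial$ be a derivation of the field $\bbC$ and let
$\Lambda=\bbC[\epsilon]/\epsilon^2$. Consider the ring homomorphism
$$\sigma:\bbC\to\Lambda,\qquad \sigma(c)=c+\epsilon\,\partial c.$$
For a variety $X$ the base change $X_\sigma=X\otimes_{\bbC,\sigma}\Lambda$
is a flat $\Lambda$-scheme with closed fiber $X$. We regard it as a
$\bbC$-scheme by means of the usual inclusion $\bbC\subset\Lambda$. Thus
$X_\sigma$ is a first order deformation of $X$. Denote its
Kodaira--Spencer class by $\kappa_\partial(X)\in H^1(X,T_X)$.

\begin{theo}\label{KS}
Let $X$ be a variety of dimension $n$. Assume that for some derivation
$\partial$ the class $\kappa_\partial(X)^n\in H^n(X,\wedge^nT_X)$ is not
zero. Then $\Ddim X=2n$.
\end{theo}

\begin{proof}
Put $\kappa=\kappa_\partial(X)$ and $Y=X\times X$. Fix an external
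product $P=E\boxtimes F$. By (\ref{range}) and Lemma \ref{ghost} it
suffices to find a nonzero composition of $2n$ $P$-ghosts which starts
at $\cO_\Delta$.

The scheme $Y'=X_\sigma\times_\bbC X$ is a first order deformation of
$Y$ with Kodaira--Spencer class $(\kappa,0)$. For $M\in D(Y)$ let
$$o_M:M\to M\otimes\Omega_Y^1[1]\to M[2]$$
be the composition of the Atiyah class of $M$ with $(\kappa,0)$. The
morphisms $o_M$ form a natural transformation $\id\to[2]$. By \cite{HT}
we have $o_M=0$ if $M$ is the restriction of a perfect complex on $Y'$.

\medskip

\noindent{\bf Step 1.} {\it Every $o_M$ is a composition of two
$P$-ghosts.}

Let $E_\sigma$ be the base change of $E$ to $X_\sigma$ and put
$P'=E_\sigma\boxtimes F$. This is a perfect complex on $Y'$ which
restricts to $P$. By flat base change and the K\"unneth formula
$$\Ext^\bullet(P',P')=
\big(\Ext^\bullet(E,E)\otimes_{\bbC,\sigma}\Lambda\big)
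\otimes_\bbC\Ext^\bullet(F,F).$$
So the restriction map $\Ext^\bullet(P',P')\to\Ext^\bullet(P,P)$ is
surjective. It follows that any morphism between finite sums of shifts
of $P$ extends to $Y'$. Then its cone $L$ extends as well, and $o_L=0$.
The claim now follows from Lemma \ref{two-ghosts}.

\medskip

\noindent{\bf Step 2.} {\it The $n$-th power of
$o_{\cO_\Delta}\in\Ext^2_Y(\cO_\Delta,\cO_\Delta)$ is not zero.}

Let $I$ be the ideal of the diagonal. The component of the Atiyah class
of $\cO_\Delta$ along the first factor is, up to sign, the class of the
extension
$$0\to\Delta_*\Omega^1_X\to\cO_Y/I^2\to\cO_\Delta\to 0.$$
So $o_{\cO_\Delta}$ is, up to sign, the image of $\kappa$ under the
Hochschild--Kostant--Rosenberg isomorphism (see \cite{Ca}). Consider the
multiplicative local-to-global spectral sequence
$$E_2^{a,b}=H^a(Y,\cE xt^b(\cO_\Delta,\cO_\Delta))=H^a(X,\wedge^bT_X)
\ \Longrightarrow\ \Ext_Y^{a+b}(\cO_\Delta,\cO_\Delta).$$
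The class $o_{\cO_\Delta}$ is locally zero and is represented by
$\pm\kappa\in E_2^{1,1}$. Hence its $n$-th power is represented by
$\pm\kappa^n\in E_2^{n,n}$. No nonzero differential ends in this term,
because $E_2^{a,b}=0$ for $b>n$. Therefore $o_{\cO_\Delta}^n\neq 0$.

\medskip

By Step 1 the morphism $o_{\cO_\Delta}^n$ is a composition of $2n$
$P$-ghosts, and the theorem follows.
\end{proof}

We also need the following standard fact.

\begin{lemma}\label{transcendental}
Let $C$ be a curve which cannot be defined over $\Qbar$. Then
$\kappa_\partial(C)\neq 0$ for some derivation $\partial$ of $\bbC$.
\end{lemma}

\begin{proof}
There is a smooth projective family of curves over a smooth irreducible
affine $\Qbar$-scheme $S$ of finite type, such that $C$ is its fiber at
a point $s\in S(\bbC)$ lying over the generic point of $S$. A tangent
vector $v$ to $S_\bbC$ at $s$ is a derivation $\Qbar(S)\to\bbC$. It
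extends to a derivation $\partial$ of $\bbC$, and $\kappa_\partial(C)$
is the value on $v$ of the Kodaira--Spencer map of the family.

Suppose that all the classes $\kappa_\partial(C)$ vanish. The
Kodaira--Spencer map is a morphism of vector bundles on $S$ which is
zero at the generic point, so it is zero. Then the family is
analytically locally trivial over the connected manifold $S(\bbC)$.
Hence $C$ is isomorphic to the fiber over a point of $S(\Qbar)$, a
contradiction.
\end{proof}

\begin{cor}\label{lower-curves}
If a curve $C$ cannot be defined over $\Qbar$, then $\Ddim C^n=2n$ for
all $n\geq 1$.
\end{cor}

\begin{proof}
Choose $\partial$ with $\kappa=\kappa_\partial(C)\neq 0$. Then
$\kappa_\partial(C^n)=\kappa_1+\dots+\kappa_n$, where $\kappa_i$ is the
class $\kappa$ on the $i$-th factor. In the algebra
$\bigoplus H^a(C^n,\wedge^bT)$ the classes $\kappa_i$ commute and
$\kappa_i^2=0$. So $\kappa_\partial(C^n)^n=n!\,\kappa_1\cdots\kappa_n$,
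which is nonzero by the K\"unneth formula. Apply Theorem \ref{KS}.
\end{proof}

\section{Exact values}\label{final}

\begin{proof}[Proof of Theorem \ref{main-fermat}]
Part a) is the case $p=n$ of Theorem \ref{forms}. The canonical bundle
of $X_{n,N}$ is the pullback of $\cO_{\bbP^n}(N/2-n-1)$, so it has a
nonzero section for $N\geq 2n+2$. Now b) follows from a) and Proposition
\ref{upper-fermat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-belyi}]
If $C$ cannot be defined over $\Qbar$, then $\Ddim C^n=2n$ by Corollary
\ref{lower-curves}. Otherwise Theorems \ref{forms} and
\ref{upper-curves} give
$$n+1\leq\Ddim C^n\leq\lceil 3n/2\rceil.$$
For $n\geq 2$ the right hand side is less than $2n$. For $n=2$ both
bounds are equal to $3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-abelian}]
The lower bound is Theorem \ref{forms}. Choose a smooth curve
$C\subset X$ which is defined over $\Qbar$, contains the origin and
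generates the group $X$. (For $n\geq 2$ a smooth complete intersection
of very ample divisors through the origin will do.) The sum map
$C^n\to X$ is then surjective, so the upper bound follows from Theorem
\ref{upper-curves}.

For $n=2$ the two bounds coincide. The Kummer surface of $X$ is related
to the stack $[X/\pm 1]$ by a Fourier--Mukai equivalence \cite{BKR}. By
Proposition \ref{functorial} b), c) it has the same diagonal dimension
as $X$.
\end{proof}

\begin{example}
Let $X\subset\bbP^{n+1}$ be the Fermat hypersurface of degree
$N\geq n+2$. Then $\cX(N,\dots,N)$ is the quotient of $X$ by a finite
group. So Corollary \ref{count} and Theorem \ref{forms} show that
$\Ddim X$ is $n+1$ or $n+2$.
\end{example}

\begin{remark}
We have not determined the exact value in the last example for
$n\geq 2$, nor in Theorem \ref{main-abelian} for $n\geq 3$. If $X$ is
defined over $\Qbar$, then all the classes $\kappa_\partial(X)$ vanish
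and Theorem \ref{KS} gives no information. We do not know whether every
variety defined over $\Qbar$ satisfies $\Ddim X\leq\dim X+1$, even in
the case of K3 surfaces.
\end{remark}

\part{Appendix}

\section{Ghost morphisms}

The two lemmas below are standard (see \cite{Ch}, \cite{Ro}). Let $P$ be
an object of a triangulated category. A morphism $f$ is called a
{\it $P$-ghost} if $\Hom(P[i],f)=0$ for all $i$. The $P$-ghosts form an
ideal which is stable under shifts.

\begin{lemma}\label{ghost}
Let $M\in\langle P\rangle_d$. Then any composition of $d$ $P$-ghosts
which starts at $M$ is zero.
\end{lemma}

\begin{proof}
This is clear for $d=1$, and the assertion passes to summands. So
consider an exact triangle $M'\to M\to M''$ with
$M'\in\langle P\rangle_{d-1}$ and $M''\in\langle P\rangle_1$. By
induction the composition of the first $d-1$ ghosts is zero on $M'$.
Hence it factors through $M''$. The last ghost kills every morphism from
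$M''$.
\end{proof}

\begin{lemma}\label{two-ghosts}
Let $Y$ be a variety and $P\in D(Y)$. Let $o:\id\to[2]$ be a natural
transformation of functors on $D(Y)$. Assume that $o_L=0$ whenever $L$
is the cone of a morphism between finite sums of shifts of $P$. Then for
every $M\in D(Y)$ the morphism $o_M$ is a composition of two $P$-ghosts.
\end{lemma}

\begin{proof}
Put $M_0=M$. For $i=0,1$ let $P_i=\Ext^\bullet(P,M_i)\otimes P$. This is
a finite sum of shifts of $P$. Complete the evaluation morphism to an
exact triangle
$$P_i\to M_i\stackrel{g_i}{\longrightarrow}M_{i+1}.$$
Every morphism from a shift of $P$ to $M_i$ factors through $P_i$, so
$g_i$ is a $P$-ghost. Consider an exact triangle
$$L\stackrel{u}{\longrightarrow}M\stackrel{g_1g_0}{\longrightarrow}M_2.$$
By the octahedral axiom $L$ is the cone of a morphism $P_1[-1]\to P_0$.
Therefore $o_M\cdot u=u[2]\cdot o_L=0$. It follows that
$o_M=(hg_1)\cdot g_0$ for some $h:M_2\to M[2]$, and both factors are
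$P$-ghosts.
\end{proof}

\begin{thebibliography}{HIMO}

\bibitem[BF]{BF} M.~Ballard, D.~Favero, Hochschild dimensions of tilting
objects, Int. Math. Res. Not. (2012), 2607--2645.

\bibitem[BFK]{BFK} M.~Ballard, D.~Favero, L.~Katzarkov, A category of
kernels for equivariant factorizations, II: further implications,
J. Math. Pures Appl. 102 (2014), 702--757.

\bibitem[Be]{Be} G.~V.~Belyi, On Galois extensions of a maximal
cyclotomic field, Math. USSR Izv. 14 (1980), 247--256.

\bibitem[BFN]{BFN} D.~Ben-Zvi, J.~Francis, D.~Nadler, Integral
transforms and Drinfeld centers in derived algebraic geometry,
J. Amer. Math. Soc. 23 (2010), 909--966.

\bibitem[BKR]{BKR} T.~Bridgeland, A.~King, M.~Reid, The McKay
correspondence as an equivalence of derived categories,
J. Amer. Math. Soc. 14 (2001), 535--554.

\bibitem[Ca]{Ca} A.~C\u{a}ld\u{a}raru, The Mukai pairing, II: the
Hochschild--Kostant--Rosenberg isomorphism, Adv. Math. 194 (2005),
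34--66.

\bibitem[Ch]{Ch} J.~D.~Christensen, Ideals in triangulated categories:
phantoms, ghosts and skeleta, Adv. Math. 136 (1998), 284--339.

\bibitem[EL]{EL} A.~Elagin, V.~A.~Lunts, Three notions of dimension for
triangulated categories, J. Algebra 569 (2021), 334--376.

\bibitem[FU]{FU} M.~Futaki, K.~Ueda, Homological mirror symmetry for
Brieskorn--Pham singularities, Selecta Math. 17 (2011), 435--452.

\bibitem[HIMO]{HIMO} M.~Herschend, O.~Iyama, H.~Minamoto, S.~Oppermann,
Representation theory of Geigle--Lenzing complete intersections,
Mem. Amer. Math. Soc. 285 (2023).

\bibitem[HT]{HT} D.~Huybrechts, R.~P.~Thomas, Deformation-obstruction
theory for complexes via Atiyah and Kodaira--Spencer classes,
Math. Ann. 346 (2010), 545--569; erratum, Math. Ann. 358 (2014).

\bibitem[Ke]{Ke} B.~Keller, On the cyclic homology of ringed spaces and
schemes, Doc. Math. 3 (1998), 231--259.

\bibitem[KLM]{KLM} D.~Kussin, H.~Lenzing, H.~Meltzer, Triangle
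singularities, ADE-chains, and weighted projective lines,
Adv. Math. 237 (2013), 194--251.

\bibitem[Ol]{Ol} N.~Olander, The diagonal dimension of curves, arXiv
preprint.

\bibitem[Or]{Or} D.~Orlov, Derived categories of coherent sheaves and
triangulated categories of singularities, in: Algebra, arithmetic, and
geometry, Vol.~II, Progr. Math. 270, Birkh\"auser, 2009, 503--531.

\bibitem[Ro]{Ro} R.~Rouquier, Dimensions of triangulated categories,
J. K-Theory 1 (2008), 193--256.

\bibitem[To]{To} B.~To\"en, The homotopy theory of dg-categories and
derived Morita theory, Invent. Math. 167 (2007), 615--667.

\end{thebibliography}

\end{document}
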